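# Homology cylinders and a splitting of the Dehn–Nielsen sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sakasai showed that the homology cobordism group of homology cylinders maps onto the group of those automorphisms of the acyclic closure of a free group which fix the boundary word. We prove that this epimorphism has a canonical homomorphic section. Its image consists of the classes of cylinders with residually nilpotent fundamental group. We then show that the automorphism group acts on a CAT(0) cube complex, transitively on the vertices and with the mapping class group as stabilizer, and we derive a presentation for it. The main tool is a Galois correspondence between parafree groups and modules.

## 1 Introduction: the inverse of the Dehn–Nielsen map

Fix $g\ge 1$, and let $\Sigma=\Sigma_{g,1}$ be the compact oriented surface of genus $g$ with connected non-empty boundary. Write $F=\pi_1\Sigma$, based on the boundary, and let $\zeta\in F$ be the boundary loop. The mapping class group $\mathcal M_{g,1}$ has a purely algebraic description.

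**Theorem 1.1** (Dehn–Nielsen). *The action on $F$ identifies $\mathcal M_{g,1}$ with the group of automorphisms of $F$ fixing $\zeta$.*

The homology cobordism group $\mathcal H_{g,1}$ of homology cylinders contains $\mathcal M_{g,1}$. It acts on Levine's acyclic closure $F^{\rm acy}$ of $F$. Let $\mathrm{Aut}_0F^{\rm acy}$ be the group of automorphisms of $F^{\rm acy}$ fixing $\zeta$. Building on the nilpotent case [GL, Ha], Sakasai determined the image of the action.

**Theorem 1.2** (Sakasai [Sa, Theorem 6.1]). *There is an exact sequence*
$$1\longrightarrow \mathcal H_{g,1}[[\infty]]\longrightarrow \mathcal H_{g,1}\xrightarrow{\ \sigma^{\rm acy}\ }\mathrm{Aut}_0F^{\rm acy}\longrightarrow 1.\tag{1.1}$$

The kernel is large; for example, it contains the homology cobordism group of homology spheres. One half of Theorem 1.1 is therefore lost, namely the homomorphism from algebra back to topology. The realization in Theorem 1.2 uses bordism and surgery, and its choices need not respect composition.

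We restore this half. Call a homology cylinder *faithful* if its fundamental group is residually nilpotent, and write $\overline M$ for the reversed cylinder.

**Theorem 6.3.**

1. *Every $\varphi\in \mathrm{Aut}_0F^{\rm acy}$ is induced by a faithful cylinder $M_\varphi$, unique up to isomorphism.*
2. *For all $\varphi,\psi$ there are faithful cylinders $M',K,M''$ with*
$$M_\varphi=M'\cdot K,\qquad M_\psi=\overline K\cdot M'',\qquad M_{\varphi\psi}=M'\cdot M''.$$
3. *The map $\varphi\mapsto[M_\varphi]$ is a homomorphism extending the inclusion of $\mathcal M_{g,1}$. It splits* (1.1), *so that*
$$\mathcal H_{g,1}\cong\mathcal H_{g,1}[[\infty]]\rtimes \mathrm{Aut}_0F^{\rm acy}.$$

The essential statement is (2): faithful cylinders multiply like reduced words. Thus the group $\mathrm{Aut}_0F^{\rm acy}$, which is defined by solving equations over $F$, is a group of 3-manifolds. Our second result describes its geometry.

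**Theorem 7.1.** *The group $\mathrm{Aut}_0F^{\rm acy}$ acts on a CAT(0) cube complex, transitively on the vertices, with vertex stabilizer $\mathcal M_{g,1}$.*

This yields a presentation of $\mathrm{Aut}_0F^{\rm acy}$ and shows that its finite subgroups are 2-groups. The earlier structural results on $\mathcal H_{g,1}$ closest to ours concern its Johnson filtration [GL, Ha] and its abelian quotients [CFK, MS].

The algebraic core of the proof is Theorem 4.7, which identifies intermediate parafree groups with submodules. It implies that two parafree groups with a common full subgroup generate their amalgamated product over their intersection. Jaikin-Zapirain and Morales [JM] decided when an amalgam along a *cyclic* subgroup is parafree. Our edge groups have full rank, and the method is different.

As a preliminary step we need the finiteness properties predicted by Baumslag's parafree conjecture, in a more precise form. We derive them from Kielak's virtual fibering theorem [Ki], whose relevance to parafree groups of dimension two was shown in [FK, FLS]. We also borrow free factor systems from [BFH]. Our null modules are modelled on link modules (see [Sh]). Lemma 5.2 is a cohomological form of the principle that malnormal surface subgroups are embedded (compare [KR]). The cube complex is a relative of Kakimizu's complex of Seifert surfaces [Ka].

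## 2 Definition of faithful homology cylinders

A *homology cylinder* $(M,i_+,i_-)$ is a compact oriented 3-manifold whose boundary is the union of two embedded copies $i_\pm(\Sigma)$ of $\Sigma$. The embeddings agree on $\partial\Sigma$ and meet only there. The map $i_+$ preserves orientation, $i_-$ reverses it, and both induce isomorphisms on homology.

The product $M\cdot M'$ glues $i_-(\Sigma)\subset M$ to $i_+(\Sigma)\subset M'$, and $\overline M=(-M,i_-,i_+)$. An equality of cylinders means a diffeomorphism respecting the markings. The smooth homology cobordism classes $[M]$ form the group $\mathcal H_{g,1}$, with $[\overline M]=[M]^{-1}$.

A homomorphism is *2-connected* if it is bijective on $H_1$ and onto on $H_2$. Such a map induces isomorphisms of all lower central quotients, by Stallings' theorem. We use the following properties of the acyclic closure $\iota\colon G\to G^{\rm acy}$; see [Le] and [Sa, §4].

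* It is functorial and 2-connected.
* A 2-connected homomorphism of finitely presented groups induces an isomorphism of closures.
* $F^{\rm acy}$ is a direct limit of finitely presented groups $G_j$ with $F\to G_j$ 2-connected.

In particular there is a natural map from $F^{\rm acy}$ to the nilpotent completion $F^{\rm nil}=\varprojlim F/\Gamma^jF$. For a cylinder we have $\sigma^{\rm acy}(M)=(i_+^{\rm acy})^{-1}i_-^{\rm acy}$.

**Definition 2.1.** A homology cylinder $M$ is *faithful* if $\pi_1M$ is residually nilpotent. Equivalently, the map $\pi_1M\to F^{\rm nil}$ determined by $i_+$ is injective.

Mapping cylinders are faithful, and so is every homology cylinder whose underlying manifold is a handlebody. A faithful cylinder is irreducible, hence aspherical. Indeed, an embedded sphere bounds a homology ball. The group of this ball is a perfect subgroup of $\pi_1M$, so it is trivial, and the Poincaré conjecture applies.

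## 3 Full subgroups of the nilpotent completion

Let $p$ be a prime and $k=\mathbb F_p$. Write $I_G$ for the augmentation ideal of $kG$. Modules are left modules, and we change sides by $x\mapsto x^{-1}$. For groups $Q\le Q'\le G$ and a commutative ring $R$, put
$$T_R(G,Q)=\ker(R[G/Q]\to R),\qquad T=T_k,$$
$$T^G(Q',Q)=\ker(k[G/Q]\to k[G/Q'])=kG\otimes_{kQ'}T(Q',Q).$$
Then $H_i(G;T_R(G,Q))=H_{i+1}(G,Q;R)$. The module $T(G,Q)$ is finitely generated exactly when $G$ is generated by $Q$ and finitely many further elements.

If $A$ and $B$ contain $Q$ and generate $G$, then
$$G=A*_QB\iff T^G(A,Q)\cap T^G(B,Q)=0.\tag{3.1}$$
The reason is that this intersection is the first homology of the coset graph. We also use the fact that, over the group algebra of a free group with field coefficients, submodules of free modules are free [Co].

**Definition 3.1.** A subgroup $G\le F^{\rm nil}$ is *full* if it is finitely generated and $H_1(G)\to H_1(F)$ is an isomorphism.

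Lifting a basis of $H_1(F)$ gives a map $F\to G$. Both maps in $F/\Gamma^jF\to G/\Gamma^jG\to F/\Gamma^jF$ are onto, hence bijective by the Hopf property. This has three consequences.

* $G$ contains a full free subgroup.
* $G$ is residually torsion-free nilpotent, and it embeds in its pro-$p$ completion $\widehat G$, which is free pro-$p$.
* Every full subgroup of $G$ has the same pro-$p$ completion as $G$.

Note also that two full groups with a common full subgroup generate a full group. From now on $G$ is full.

**Definition 3.2.** Let $H$ be a normal subgroup of $p$-power index in $G$, and let $\chi\colon H\to\mathbb Z$ be an epimorphism. Write $N=\ker\chi$ and choose $t$ with $\chi(t)=1$. Let $\Lambda^\pm$ be the Novikov completions of $kH$ with respect to $\pm\chi$.

The pair $(H,\chi)$ is *adapted* to a finitely generated $kG$-module $U$ if $\Lambda^\pm\otimes_{kH}U=0$. It is *adapted* to a full free subgroup $E\le G$ if it is adapted to $T(G,E)$ and $\chi(E\cap H)=\mathbb Z$. A *fibering* is a pair adapted to some full free subgroup.

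For RFRS groups, and in particular for $G$, the algebra $kG$ has a Hughes-free division ring $\mathcal D$, which is universal [JZ, Corollary 1.3]. So a square matrix with invertible augmentation is invertible over $\mathcal D$. We use Kielak's theorem in the following form.

**Theorem 3.3** ([Ki, Theorems 4.13 and 5.2]; for all fields [Fi, Theorem 5.2]). *Let $G=G_0\ge G_1\ge\cdots$ be normal subgroups of finite index with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbb Q)$. Let $B$ be a square matrix over $kG$ which is invertible over $\mathcal D$. Then for some $i$ there is a non-empty open set $\Omega=-\Omega$ of non-zero characters of $G_i$ whose Novikov rings all have zero tensor product with $\operatorname{coker}B$.*

The finite index subgroup constructed in the cited proofs is a term of the given chain, as stated here.

**Lemma 3.4.** *Suppose given finitely many full free subgroups of $G$, and finitely many finitely generated $kG$-modules $U$ with $H_0(G;U)=0$. Then there is a fibering adapted to all of them. A module to which a fibering is adapted is finitely generated over $kN$.*

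*Proof.* Put $G_{i+1}=[G_i,G_i]G_i^p$. Open subgroups of $\widehat G$ are free pro-$p$, so $H_1(G_i)$ has no $p$-torsion. Hence the chain satisfies the hypothesis of Theorem 3.3.

Each given module $U$ satisfies $U=I_GU$, and so does each $T(G,E)$. Their direct sum is therefore a quotient of $\operatorname{coker}(1-B)$, where $B$ has entries in $I_G$. Theorem 3.3 provides $H$ and $\Omega$.

For each given $E$, the image of $E\cap H$ in $H_1(H)/\text{torsion}$ has finite index prime to $p$. Let $m$ be the product of these indices. Let $\chi_0$ be the restriction to $H$ of an epimorphism $G\to\mathbb Z$. Then $\chi_0(E\cap H)$ has $p$-power index in $\mathbb Z$.

Choose an integral character $\chi_1$ on a ray meeting $\Omega$. For large $j$, let $\chi$ be the primitive character on the ray of $\chi_0+jm\chi_1$; this ray meets $\Omega$. The index of $\chi(E\cap H)$ in $\mathbb Z$ divides $m$ and is prime to $m$, so it is $1$.

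For the last assertion, let $u$ be a column of $kH$-generators of $U$. Truncating the Novikov coefficients gives relations $u=B_+u$ and $u=B_-u$ over $kH$, where $\pm\chi>0$ on every term of $B_\pm$. If $c$ bounds $|\chi|$ on these terms, the entries of $t^ju$ with $0\le j<c$ generate $U$ over $kN$. ∎

**Proposition 3.5.** *Let $(H,\chi)$ be adapted to a full free subgroup $E$.*

1. *We have $G=NE$ and $N=A*L$, where $A$ is finitely generated and $L\le E$. Moreover $E\cap N$ is generated by $L$ and finitely many elements.*
2. *No non-trivial finitely generated subgroup of $N$ is normalized by an element of $H\setminus N$.*
3. *The group $N$ is free. The group $G$ is finitely presented, and $\operatorname{cd}G\le2$.*

*Proof.* (1) Choose a basis $t,x_1,\dots,x_r$ of $E\cap H$ with $\chi(t)=1$ and $\chi(x_i)=0$. Then $E\cap N$ has the basis $x_{ij}=t^jx_it^{-j}$. We have $G=HE=NE$, so $T(G,E)=T(N,E\cap N)$ over $kN$. By Lemma 3.4, $N$ is generated by the $x_{ij}$ and finitely many elements $a_l$.

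The algebra $kG$ embeds in $k[[\widehat G]]$. This is a ring of non-commutative power series, so it embeds in a division ring $\mathcal U$. The elements $x_{ij}-1$ are linearly independent in $V=\mathcal U\otimes_{kN}I_N$. Indeed, for large $a$, any finite set of the $x_{ij}$ is part of a basis of $E\cap\chi^{-1}(p^a\mathbb Z)$. It is then part of a basis of the pro-$p$ completion of $\chi^{-1}(p^a\mathbb Z)$. So there are derivations $N\to k[[\widehat G]]$ with arbitrary values on this set.

The span of the $a_l-1$ in $V$ is finite-dimensional. Its intersection with the span of all $x_{ij}-1$ therefore involves only indices $|j|\le c$, for some $c$. Put
$$A=\langle a_l,\ x_{ij}\ (|j|\le c)\rangle,\qquad L=\langle x_{ij}\ (|j|>c)\rangle.$$
The $x_{ij}-1$ with $|j|>c$ are independent modulo the span of $I_A$. Hence $kN\,I_A\cap kN\,I_L=0$, and (3.1) gives $N=A*L$.

(2) Suppose that $h\in H\setminus N$ normalizes a finitely generated subgroup $B\le N$. The closure of $\langle B,h\rangle$ in $\widehat H$ is free pro-$p$. The closure of $B$ is a topologically finitely generated normal subgroup of it. Its index is infinite, because $\chi$ extends to $\widehat H\to\mathbb Z_p$. Such a subgroup is trivial [RZ, Theorem 8.6.5].

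(3) By the theorems of Grushko and Kurosh, $N=A*L$ has finitely many conjugacy classes of non-cyclic freely indecomposable free factors, all finitely generated. Conjugation by $t$ permutes them, so by (2) there are none. Thus $A$ and $N$ are free.

Present $H=N\rtimes\langle t\rangle$ using a basis of $A$, the $x_{ij}$ with $|j|>c$, and $t$. The relations $tx_{ij}t^{-1}=x_{i,j+1}$ eliminate all but finitely many generators and relations. Finally $\operatorname{cd}H\le2$ and $G$ is torsion-free, so $\operatorname{cd}G\le 2$ by Serre's theorem. ∎

In the next two lemmas $(H,\chi)$ is a fibering.

**Lemma 3.6.** *Let $R$ be $\mathbb Z$ or a field, and let $U$ be an $RH$-module which is free over $R$. Suppose that over $RN$ it is the direct sum of a finitely presented module and a free module. Then $U$ is projective over $RN$.*

*Proof.* A *free factor system* $\mathcal F$ is a finite set of conjugacy classes of non-trivial finitely generated subgroups $B_i$ such that $B_1*\dots*B_s$ is a free factor of $N$. Its complexity is $\sum(2\operatorname{rank}B_i-1)$, which drops under proper refinement.

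Put $O_{\mathcal F}=N\sqcup\bigsqcup_i N/B_i$. Say that $\mathcal F$ *carries* $U$ if $U$ is a summand of a sum of modules induced from the $B_i$ and from the trivial group. Equivalently, $U$ is a summand of $R[O_{\mathcal F}]\otimes_RU$. Some system carries $U$, since a finite presentation involves only finitely many basis elements of $N$. Choose one, $\mathcal F$, of least complexity.

The system $\mathcal F'=t\mathcal Ft^{-1}$ also carries $U$. Hence $U$ is a summand of $R[O_{\mathcal F}\times O_{\mathcal F'}]\otimes_R U$. By Kurosh's theorem, the non-trivial stabilizers in $O_{\mathcal F}\times O_{\mathcal F'}$ form a free factor system refining both $\mathcal F$ and $\mathcal F'$. This system carries $U$, so minimality gives $\mathcal F=\mathcal F'$. By Proposition 3.5(2), $\mathcal F$ is empty. Thus $U$ is a summand of the free module $RN\otimes_RU$. ∎

Every $RH$-module $U$ fits into the exact sequence
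$$0\to RH\otimes_{RN}U\to RH\otimes_{RN}U\to U\to0,\tag{3.2}$$
whose first map is $h\otimes u\mapsto ht\otimes t^{-1}u-h\otimes u$.

Suppose that $U$ is an $RG$-module which is finitely generated projective over $RN$. Its projective dimension over $RG$ is finite, because $\operatorname{cd}G\le2$. So this dimension equals the one over $RH$. By (3.2), $U$ has a resolution of length one by finitely generated projective $RG$-modules.

**Lemma 3.7.** *Let $(H,\chi)$ be adapted to $E$, and let $E\le Q\le G$. Suppose that $T^G(Q,E)$ is finitely generated over $kN$. Then $T_{\mathbb Z}(G,Q)$ is finitely generated projective over $\mathbb ZN$, and $H_2(G,Q;\mathbb Z)$ is torsion-free.*

*Proof.* Since $G=NE$, the hypothesis says that $Q\cap N$ is generated by $E\cap N$ and finitely many elements. So it is generated by $L$ and finitely many elements. Hence $T_{\mathbb Z}(G,Q)=T_{\mathbb Z}(N,Q\cap N)$ is the quotient of
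$$T_{\mathbb Z}(N,L)\cong(\mathbb ZN)^{\operatorname{rank}A}$$
by a finitely generated submodule. Lemma 3.6 shows that it is projective. It then has a projective resolution of length one over $\mathbb ZG$, so $H_1(G;T_{\mathbb Z}(G,Q))$ is a subgroup of a free abelian group. ∎

## 4 Structure of the lattice of full subgroups

**Definition 4.1.** A $kG$-module $U$ is *null* if $H_*(G;U)=0$ and there is a resolution $0\to V_1\to V_0\to U\to0$ by finitely generated projective modules. Its *dual* is $U^\vee=\operatorname{Ext}^1_{kG}(U,kG)$.

For null $U$ we have $\operatorname{Hom}(U,kG)=0$, since $U=I_GU$ and $\bigcap_j I_G^j=0$. Dualizing the resolution shows that $U\mapsto U^\vee$ is an exact contravariant involution on null modules. It commutes with induction from a full subgroup.

**Lemma 4.2.** *Let $(H,\chi)$ be a fibering. Let $U$ be a $kG$-module with $H_0(G;U)=0$ which is finitely generated over $kN$. Then $U$ is null if and only if it is finitely presented over $kN$. In that case it is free over $kN$.*

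*Proof.* As $G/H$ is a $p$-group, we have $H_0(H;U)=0$. For the same reason, $H_*(G;U)=0$ is equivalent to $H_*(H;U)=0$.

Suppose that $U$ is finitely presented over $kN$. It is then free over $kN$ by Lemma 3.6, and (3.2) gives the required resolution. The groups $H_1(H;U)$ and $H_0(H;U)$ are the kernel and cokernel of $t-1$ on the finite-dimensional space $H_0(N;U)$. So both vanish.

Conversely, let $U$ be null. Tensoring its resolution over $kH$ with $k[H/N]$ gives a map of finitely generated free $k[t^{\pm1}]$-modules. This map is bijective at $t=1$, hence injective. So $H_1(N;U)=0$. The kernel $V$ of an epimorphism $(kN)^d\to U$ is free, and $H_0(N;V)$ embeds in $k^d$. Thus $V$ has finite rank. ∎

**Proposition 4.3.**

1. *Kernels, images and cokernels of homomorphisms between null modules are null. In the resulting abelian category, every object has finite length.*
2. *If $Q\le G$ is full, then $T(G,Q)$ is null.*
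3. $H_2(G;\mathbb Z)=0$.

*Proof.* (1) Choose a fibering adapted to the source and the target. The cokernel is finitely presented over $kN$, so it is null and $kN$-free. The image is then a $kN$-summand of the target, and it is null for the same reason. The kernel is a $kN$-summand of the source. Its $H_0$ vanishes because $H_1$ of the image does. So the kernel is null too.

Now fix a fibering adapted to a null module $U$. By Lemma 4.2, the quotient of $U$ by any null submodule is $kN$-free. So the $kN$-rank of $U$ bounds the length of chains of null submodules.

(2) Choose a full free subgroup $E\le Q$ and a fibering adapted to $E$ and to $T^G(Q,E)$. Apply Lemmas 3.7 and 4.2.

(3) The group $H_2(G)$ embeds in $H_2(G,E)$. The latter is finitely generated, and by (2) it vanishes modulo every prime. ∎

From now on, *simple* and *length* refer to the category of null modules.

**Corollary 4.4.** *The map $F^{\rm acy}\to F^{\rm nil}$ is injective, and its image is an increasing union of full subgroups.*

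*Proof.* Write $F^{\rm acy}=\varinjlim G_j$ as in Section 2. The image $G_j'$ of $G_j$ in $F^{\rm nil}$ is full. So it is finitely presented with $H_2(G_j')=0$, and $G_j\to G_j'$ is 2-connected. Hence $G_j\to G_j^{\rm acy}=F^{\rm acy}$ factors through $G_j'$. ∎

**Lemma 4.5.** *Let $Q\le G$ be full. A non-trivial element of $G$ fixes at most one point of $G/Q$, and it fixes no non-zero vector of $T(G,Q)$.*

*Proof.* Let $C$ be the centralizer of $x\ne1$. It is closed in the pro-$p$ topology for every $p$.

The group $C$ is cyclic. Indeed, the centralizer of $x$ in $\widehat G$ is procyclic, and the lower central factors of $\widehat G$ are torsion-free. So $C$ embeds as a subgroup of rank one in some $\Gamma^jG/\Gamma^{j+1}G$.

Since $C$ is closed, $k[C\backslash G]$ embeds in a product of finite modules with trivial composition factors. For null $U$, the functor $\operatorname{Tor}_1^{kG}(-,U)$ is left exact, commutes with products, and vanishes on these finite modules. Therefore
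$$U^C=H_1(C;U)=\operatorname{Tor}_1^{kG}(k[C\backslash G],U)=0.$$
This applies to $U=T_{\mathbb F_p}(G,Q)$ for every prime $p$.

Suppose that $x$ fixes two points of $G/Q$. Their $C$-orbits are finite. If one orbit has $m>1$ points, its sum is a non-zero $C$-invariant vector of $T_{\mathbb F_p}(G,Q)$ for $p\mid m$. Otherwise the difference of the two points is such a vector. Both cases are impossible.

Finally, the support of a non-zero fixed vector of $T(G,Q)$ would contain two points fixed by a power of $x$. ∎

The next lemma is the key step.

**Lemma 4.6.** *Let $S$ be a simple null module in which no non-trivial element of $G$ fixes a non-zero vector. Let $U$ be null, and let $G$ act diagonally on $U\otimes_kU$. Then every $kG$-homomorphism $S\to U\otimes_kU$ is zero.*

*Proof.* Choose a fibering adapted to $S$ and $U$, and choose $kN$-bases of both. For a vector $v$ of a based free $kN$-module, let $|v|$ be the number of its non-zero coordinates over $k$.

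The module $U\otimes U$ has the $kN$-basis $b\otimes nb'$, where $b,b'$ are basis elements of $U$ and $n\in N$. The image of $S$ is a finitely generated $kN$-submodule, hence free, hence null by Lemma 4.2. So a non-zero homomorphism is injective, and we may assume $S\subset U\otimes U$.

**Step 1.** *For every $v\in S$, the numbers $|t^jv|$, measured in $S$, are bounded.*

The submodule $S$ lies in the $kN$-span $V$ of the $b\otimes nb'$ with $n$ in some finite set. Regard elements of $U\otimes U$ as matrices over $k$. There is a constant $c$ such that each element of $V$ has at most $c$ non-zero entries in each row and each column.

A matrix of this kind with $s$ non-zero entries has rank at least $s/2c^2$. To see this, select a non-zero entry. Delete all rows meeting its column in a non-zero entry, and all columns meeting its row in one. Then repeat. Each step deletes at most $2c^2$ non-zero entries, and the selected entries form a diagonal submatrix.

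The tensors $t^jv$ lie in $V$ and all have the same rank. So $|t^jv|$ is bounded when measured in $V$. By Lemma 3.6, $(U\otimes U)/S$ is projective over $kN$. Hence there is a $kN$-linear retraction $V\to S$. It multiplies $|\cdot|$ by at most a constant, and the claim follows.

**Step 2.** *Some element of $H\setminus N$ fixes a non-zero vector of $S$.*

Choose $v\neq0$ in $S$ for which $m=\sup_{j\ge0}|t^jv|$ is least. As $k$ is finite, along a subsequence of the $j$ we can write
$$t^jv=\sum_{a=1}^s n_{j,a}w_a.$$
Here the vectors $w_a\ne0$ are independent of $j$, the $n_{j,a}$ lie in $N$, and $n_{j,a}^{-1}n_{j,a'}$ leaves every finite set when $a\ne a'$.

Fix $i\ge0$. For large $j$ in the subsequence, the terms of
$$t^{i+j}v=\sum_a(t^in_{j,a}t^{-i})\,t^iw_a$$
have disjoint supports. Hence $\sum_a|t^iw_a|\le m$ for all $i\ge 0$. The minimality of $m$ forces $s=1$.

Thus $t^jv=nw_1$ and $t^{j'}v=n'w_1$ for some $j\ne j'$ and some $n,n'\in N$. The element $n'^{-1}t^{j'-j}n$ fixes $w_1$, contrary to the hypothesis. ∎

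**Theorem 4.7** (Galois correspondence). *Let $Q\le G$ be full. Then $Q'\mapsto T^G(Q',Q)$ is an order-preserving bijection from the full subgroups between $Q$ and $G$ to the null submodules of $T(G,Q)$.*

*Proof.* The module $T^G(Q',Q)$ is null by Proposition 4.3. It determines $Q'$, since it contains $xQ-Q$ exactly when $x\in Q'$. By induction on length, it suffices to realize a simple null submodule $S\subset T(G,Q)$.

Give $k[G/Q]$ the coalgebra structure in which the cosets are group-like. Put $C=k[G/Q]/S$ and $U=T(G,Q)/S$. Comultiplication induces a $kG$-map $S\to C\otimes C$. Its composites with the two counits vanish, so its image lies in $U\otimes U$. By Lemmas 4.5 and 4.6 it is zero.

Hence $C$ is a quotient coalgebra. It is spanned by group-like elements, and distinct group-like elements are linearly independent. Therefore $C=k[G/Q']$ for a subgroup $Q'\ge Q$, and $S=T^G(Q',Q)$.

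It remains to show that $Q'$ is full. It is finitely generated because $S$ is. Since $H_1(Q',Q;k)=H_0(G;S)=0$, the split injection $H_1(Q)\to H_1(Q')$ has finite cokernel. So the kernel of $H_1(Q')\to H_1(G)$ is finite. By Proposition 4.3(3), this kernel is $H_2(G,Q';\mathbb Z)$.

Choose a full free subgroup $E\le Q$ and a fibering adapted to $E$, to $T^G(Q,E)$ and to $S$. Then $T^G(Q',E)$ is finitely generated over $kN$. By Lemma 3.7 the kernel is torsion-free, so it is trivial. ∎

**Theorem 4.8.** *Let $A$ and $B$ be full groups with a common full subgroup. Then $A\cap B$ is full, and $\langle A,B\rangle=A*_{A\cap B}B$.*

*Proof.* Let $E$ be the common full subgroup and $G=\langle A,B\rangle$. The module $T^G(A,E)\cap T^G(B,E)$ is null. So it equals $T^G(Q,E)$ for a full group $Q$. Testing the vectors $xE-E$ gives $Q=A\cap B$. Passing to $k[G/Q]$, we obtain $T^G(A,Q)\cap T^G(B,Q)=0$. Now apply (3.1). ∎

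## 5 Construction of faithful homology cylinders

In what follows, $\alpha,\beta,\gamma,\delta$ denote elements of $\mathrm{Aut}_0F^{\rm acy}$. We call $F_\alpha=\alpha(F)$ a *level*. It is a full free group containing $\zeta$. By Theorem 1.1, $F_\alpha=F_\beta$ if and only if $\alpha^{-1}\beta\in\mathcal M_{g,1}$.

By Corollary 4.4, some full group contains both $F_\alpha$ and $F_\beta$. By Theorems 4.7 and 4.8 and finiteness of length, there is a smallest one. We denote it by $P(\alpha,\beta)$.

A faithful cylinder $M$ *joins $\alpha$ to $\beta$* if $\sigma^{\rm acy}(M)=\alpha^{-1}\beta$. In that case we embed $\pi_1M$ in $F^{\rm acy}$ by $\alpha\,(i_+^{\rm acy})^{-1}\iota$. The image is full, and $i_+$, $i_-$ induce $\alpha|_F$, $\beta|_F$. This is the only embedding for which $i_+$ induces $\alpha|_F$, since $F$ surjects onto all nilpotent quotients of $\pi_1M$.

**Lemma 5.1.** *Up to isomorphism, at most one faithful cylinder $M$ joins $\alpha$ to $\beta$. Its group is $P=P(\alpha,\beta)$, and $T(P,F_\alpha)^\vee\cong T(P,F_\beta)$.*

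*Proof.* We have $P\le\pi_1M$, and $\partial M$ lifts to the corresponding covering space. This covering is aspherical, so its second homology is $H_2(P)=0$. The lifted boundary component is thus null-homologous. Hence the covering is compact and has no other boundary component, so it has degree one.

Given a second such cylinder, the identification of the boundaries extends to a homotopy equivalence. Waldhausen's theorem [He, Theorem 13.6] deforms it, relative to the boundary, to a diffeomorphism.

The last assertion is the duality $H^2(M,i_+\Sigma;kP)\cong H_1(M,i_-\Sigma;kP)$. ∎

**Lemma 5.2.** *Let $G$ be a full group containing a level $F_\delta$. Let $Q\le G$ contain $\zeta$. If $T(G,Q)$ is isomorphic to a submodule of $T(G,F_\delta)$, then $F_\delta\le Q$.*

*Proof.* By Lemma 4.5, $F_\delta$ permutes the other cosets in $G/F_\delta$ freely. So $T(G,F_\delta)$ is free over $kF_\delta$, and therefore so is $V=T(G,Q)$.

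The map $x\mapsto xQ-Q$ is a derivation $F_\delta\to V$ vanishing on $\zeta$. Such derivations form the group
$$H^1(\Sigma,\partial\Sigma;V)\cong H_1(\Sigma;V)=0.$$
Hence $xQ=Q$ for all $x\in F_\delta$. ∎

**Lemma 5.3.** *Let $Y$ be a compact orientable aspherical 3-manifold and $j\colon\Sigma\to\partial Y$ an embedding. Suppose that a full group $Q\ge F_\alpha$ is identified with a subgroup of $\pi_1Y$ in such a way that $j$ induces $\alpha|_F$. Then a faithful cylinder with group $Q$ joins $\alpha$ to some $\delta$.*

*Proof.* Lift $j$ to the covering with group $Q$. The relative core theorem [Mc] gives a compact submanifold $M$ with group $Q$ which meets the boundary of the covering exactly in $j(\Sigma)$. We may take $M$ aspherical, since the covering is.

Then $H_*(M,j\Sigma)=H_*(Q,F_\alpha)=0$. By duality, the closure $R$ of $\partial M\setminus j(\Sigma)$ also satisfies $H_*(M,R)=0$. So $R$ is a connected surface of genus $g$ with one boundary circle. Put $i_+=j$, orient $M$ accordingly, and parametrize $R$ by $i_-$. Take $\delta=\alpha\,\sigma^{\rm acy}(M)$. ∎

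**Theorem 5.4.** *Any $\alpha$ and $\beta$ are joined by a faithful cylinder.*

*Proof.* Put $P=P(\alpha,\beta)$. Let $R_\alpha$ and $R_\beta$ be copies of $\Sigma$, glued along their boundaries to form a closed surface $\partial X$. Embed it in a complex $X=K(P,1)$ so as to induce $\alpha|_F$ and $\beta|_F$. As $H_2(P)=0$, there is a class $z\in H_3(X,\partial X)$ whose boundary is the fundamental class.

**Step 1.** *$(X,\partial X)$ satisfies Poincaré duality.*

We show that
$$\cap z\colon H^*(X,R_\alpha;\mathbb ZP)\to H_{3-*}(X,R_\beta;\mathbb ZP)$$
is bijective. The target is $T_{\mathbb Z}(P,F_\beta)$, concentrated in homological degree one. The source is $\operatorname{Ext}^{*-1}(T_{\mathbb Z}(P,F_\alpha),\mathbb ZP)$.

Choose a fibering adapted to both levels. By Lemma 3.7 and the dual of (3.2), the source is concentrated in degree two. There it equals $\operatorname{Hom}_{\mathbb ZN}(T_{\mathbb Z}(P,F_\alpha),\mathbb ZN)$. So $\cap z$ is a single map $\phi$ between finitely generated projective $\mathbb ZN$-modules.

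Modulo any prime, $\phi$ becomes a map of null modules $T(P,F_\alpha)^\vee\to T(P,F_\beta)$. By Theorem 4.7 its image is $T^P(Q,F_\beta)$ for a full group $Q$. Up to sign, the composite
$$H^1(R_\alpha;kP)\to H^2(X,R_\alpha;kP)\to H_1(X,R_\beta;kP)$$
is Poincaré duality on $R_\alpha$, followed by the map induced by $(R_\alpha,\partial R_\alpha)\subset(X,R_\beta)$. So the image contains $xF_\beta-F_\beta$ for all $x\in F_\alpha$. Thus $Q\ge F_\alpha$, and $Q=P$ by minimality.

Hence $\phi$ is onto modulo the prime. The same holds with $\alpha$ and $\beta$ exchanged. The two modules therefore have equal length, and $\phi$ is bijective modulo every prime.

Let $C=\operatorname{coker}\phi$. The finitely generated abelian group $H_0(N;C)$ is divisible, so it is zero. By Lemma 3.6, $\mathbb Q\otimes C$ is free over $\mathbb QN$, so it is zero too. Thus $C$ has finite exponent. Being divisible, it vanishes. The kernel of $\phi$ is then a projective $\mathbb ZN$-summand which is zero modulo every prime, so it vanishes as well.

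The chain complexes involved are equivalent to finite projective complexes. So duality holds for all coefficients, and the five lemma gives duality for $(X,\partial X)$.

**Step 2.** *A double of $X$ is homotopy equivalent to a closed 3-manifold.*

Separate $R_\alpha$ from $R_\beta$ in $\partial X$ by an annulus. Glue $X$ to its mirror image $X'$ along $R_\alpha\sqcup R_\beta$. By the gluing theorem for Poincaré complexes [Wa, Theorem 2.1], the result $W$ is an aspherical Poincaré pair. Its boundary is a $\pi_1$-injective torus, whose group is generated by $\zeta$ and the stable letter $\mu$. Let $Z$ be the double of $W$. Then $\pi_1Z$ is an orientable $PD_3$ group.

Keep the fibering $(H,\chi)$ of Step 1. Let $\Pi\le\pi_1W$ be the preimage of $H$ under the folding map $\pi_1W\to P$. It is generated by $H$, a copy $H'$, and $\mu$, with relations
$$x'=x\quad(x\in F_\beta\cap H),\qquad x'=\mu x\mu^{-1}\quad(x\in F_\alpha\cap H).$$
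For $m>0$ define $\chi_m\colon\Pi\to\mathbb Z$ to be $\chi$ on $H$ and on $H'$, with $\chi_m(\mu)=m$. We claim that its kernel is finitely generated when $m$ is large.

Let $\Lambda$ be the Novikov completion of $k\Pi$ for $\chi_m$ or for $-\chi_m$. Put $J=\Lambda\otimes_{k\Pi} T(\Pi,\langle\mu\rangle)$. Let $[x]\in J$ be the class of $x\langle\mu\rangle-\langle\mu\rangle$, so that $[xy]=[x]+x[y]$ and $[\mu]=0$.

Choose finite generating sets of $H$, $F_\alpha\cap H$ and $F_\beta\cap H$. Let $u$, $u_\alpha$, $u_\beta$ be the corresponding columns of classes. Since the fibering is adapted to both levels, for $\nu=\alpha,\beta$ we have
$$u=C_\nu u_\nu,\qquad u_\nu=D_\nu u.$$
Here $C_\nu$ has entries in the Novikov ring of $H$ and $D_\nu$ has entries in $kH$. Neither depends on $m$.

The same equations hold with primes, and $u'_\beta=u_\beta$, $u'_\alpha=\mu u_\alpha$. Therefore
$$u=C_\beta D'_\beta C'_\alpha\,\mu\,D_\alpha\,u,\qquad u=C_\alpha\,\mu^{-1}D'_\alpha C'_\beta D_\beta\,u.$$
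For large $m$, one of these two matrices has strictly positive valuation: the first for $\chi_m$, the second for $-\chi_m$. Hence $u=0$, then $u'=0$, and so $J=0$ for both signs.

The truncation argument of Lemma 3.4 now shows that $T(\Pi,\langle\mu\rangle)$ is finitely generated over $\ker\chi_m$. This group acts freely on $\Pi/\langle\mu\rangle$, so the module maps onto its augmentation ideal. This proves the claim.

We now quote two results.

* A $PD_3$ pair whose group maps onto $\mathbb Z$ with finitely generated kernel is the group pair of a compact aspherical 3-manifold [BKK, Theorem 2].
* A $PD_3$ group which contains the group of a closed aspherical 3-manifold is itself such a group [FLW, Theorem 1.4].

Apply the first result to $\Pi$ with its peripheral tori, and double the resulting manifold. The group of the double has finite index in $\pi_1Z$. The second result then gives a closed orientable aspherical 3-manifold $Y$ and a homotopy equivalence $f\colon Y\to Z$.

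**Step 3.** *Extraction of the cylinder.*

The two copies of $R_\alpha$ in $Z$ form a closed, two-sided, non-separating, $\pi_1$-injective surface $\Xi$. We realize the resulting splitting of $\pi_1Y$ by a classical argument (compare [FG]).

Make $f^{-1}(\Xi)$ incompressible [He, Lemma 6.5], with as few components as possible. It is non-empty. The group of each component has some finite index $d$ in $\pi_1\Xi$. The component lifts to an embedded surface in the covering of $Y$ with group $\pi_1\Xi$, where it represents $d$ times a generator of $H_2$. So $d=1$.

Consider the induced map from the tree dual to $f^{-1}(\Xi)$ to the tree dual to $\Xi$. Every edge has the same stabilizer as its image. If two adjacent edges had the same image, they would come from two distinct parallel components. A homotopy of $f$ would remove both, contrary to minimality. So the map of trees is an isomorphism.

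Cutting $Y$ along the surface therefore gives a compact aspherical manifold whose group contains $P$. One of its boundary components has group $\pi_1\Xi$. By Nielsen's theorem we may identify this component with $\Xi\supset R_\alpha$.

By Lemma 5.3, a faithful cylinder with group $P$ joins $\alpha$ to some $\delta$. Lemma 5.1 and Step 1 give
$$T(P,F_\delta)\cong T(P,F_\alpha)^\vee\cong T(P,F_\beta).$$
So $F_\delta=F_\beta$ by Lemma 5.2. Changing $i_-$ by a mapping class makes $\delta=\beta$. ∎

## 6 Main results

Write $M(\alpha,\beta)$ for the faithful cylinder joining $\alpha$ to $\beta$. It depends only on $\alpha^{-1}\beta$, and $\overline{M(\alpha,\beta)}=M(\beta,\alpha)$.

The group of $M(\alpha,\delta)\cdot M(\delta,\beta)$ is $P(\alpha,\delta)*_{F_\delta}P(\delta,\beta)$. Theorem 4.8 and Lemma 5.1 therefore give
$$M(\alpha,\delta)\cdot M(\delta,\beta)=M(\alpha,\beta)\iff P(\alpha,\delta)\cap P(\delta,\beta)=F_\delta.\tag{6.1}$$

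We first show that every intermediate full group comes from cutting the cylinder.

**Lemma 6.1.** *Let $Q$ be full, with $F_\alpha\le Q\le P(\alpha,\beta)$. Then there is a $\delta$ with*
$$P(\alpha,\delta)=Q,\qquad M(\alpha,\beta)=M(\alpha,\delta)\cdot M(\delta,\beta).$$
*The first condition alone determines the level $F_\delta$.*

*Proof.* Put $P=P(\alpha,\beta)$. Lemma 5.3, applied to $Y=M(\alpha,\beta)$, gives $\delta$ with $P(\alpha,\delta)=Q$. We have $T(Q,F_\delta)\cong T(Q,F_\alpha)^\vee$, so $F_\delta$ is unique by Lemma 5.2.

Dualizing the inclusion $T^P(Q,F_\alpha)\subset T(P,F_\alpha)$ gives an epimorphism
$$T(P,F_\beta)\longrightarrow T^P(Q,F_\alpha)^\vee\cong T^P(Q,F_\delta).$$
By Theorem 4.7 its kernel is $T^P(Q^\perp,F_\beta)$ for a full group $Q^\perp\ge F_\beta$. Hence
$$T(P,Q^\perp)\cong T^P(Q,F_\delta)\subset T(P,F_\delta).\tag{6.2}$$
Lemma 5.2 shows that $F_\delta\le Q^\perp$.

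The group $\langle Q,Q^\perp\rangle$ is therefore full. It contains $F_\alpha$ and $F_\beta$, so it equals $P$. Consequently the natural map $T^P(Q,F_\delta)\to T(P,Q^\perp)$ is onto. By (6.2) its source and target have the same length, so it is injective. This gives $Q\cap Q^\perp=F_\delta$. Since $P(\delta,\beta)\le Q^\perp$, criterion (6.1) applies. ∎

**Proposition 6.2.** *For any $\alpha,\beta,\gamma$ there is a $\delta$ such that*
$$\begin{aligned}M(\alpha,\beta)&=M(\alpha,\delta)\cdot M(\delta,\beta),\\ M(\beta,\gamma)&=M(\beta,\delta)\cdot M(\delta,\gamma),\\ M(\alpha,\gamma)&=M(\alpha,\delta)\cdot M(\delta,\gamma).\end{aligned}$$
*Moreover $P(\beta,\delta)=P(\beta,\alpha)\cap P(\beta,\gamma)$.*

*Proof.* The group $Q=P(\beta,\alpha)\cap P(\beta,\gamma)$ is full by Theorem 4.8. Apply Lemma 6.1 with this $Q$ to $M(\beta,\alpha)$ and to $M(\beta,\gamma)$. The two resulting levels agree. Criterion (6.1) depends only on levels, so a single $\delta$ gives the first two equalities.

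Now $P(\alpha,\delta)\cap P(\delta,\gamma)$ is contained in $Q=P(\delta,\beta)$. By (6.1), $P(\alpha,\delta)\cap Q=F_\delta$. So $P(\alpha,\delta)\cap P(\delta,\gamma)=F_\delta$, and (6.1) gives the third equality. ∎

**Theorem 6.3.**

1. *Every $\varphi\in \mathrm{Aut}_0F^{\rm acy}$ is induced by a faithful cylinder $M_\varphi$, unique up to isomorphism.*
2. *For all $\varphi,\psi$ there are faithful cylinders $M',K,M''$ with $M_\varphi=M'\cdot K$, $M_\psi=\overline K\cdot M''$ and $M_{\varphi\psi}=M'\cdot M''$.*
3. *The map $\varphi\mapsto[M_\varphi]$ is a homomorphism extending the inclusion of $\mathcal M_{g,1}$. It splits* (1.1).

*Proof.* Part (1) is Theorem 5.4 together with Lemma 5.1, with $M_\varphi=M(1,\varphi)$.

For (2), apply Proposition 6.2 to $(\alpha,\beta,\gamma)=(1,\varphi,\varphi\psi)$, and note that $M(\varphi,\varphi\psi)=M_\psi$. Take $M'=M(1,\delta)$, $K=M(\delta,\varphi)$ and $M''=M(\delta,\varphi\psi)$.

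For (3), we compute in $\mathcal H_{g,1}$:
$$[M_\varphi][M_\psi]=[M'][K][K]^{-1}[M'']=[M_{\varphi\psi}].$$
If $\varphi$ is a mapping class, its mapping cylinder is faithful, and so it is $M_\varphi$. ∎

**Remark 6.4.** The map $\sigma^{\rm acy}$ factors through the topological homology cobordism group, so the topological version of (1.1) splits too. In both categories, $H_*(\mathrm{Aut}_0F^{\rm acy})$ is a direct summand of $H_*(\mathcal H_{g,1})$. The theorem does not determine the kernel $\mathcal H_{g,1}[[\infty]]$.

## 7 A refinement: the cube complex of levels

Take $k=\mathbb F_2$. For full groups $Q\le Q'$, let $\ell(Q',Q)$ be the length of $T(Q',Q)$. By Theorem 4.7 and the Jordan–Hölder theorem, this is the length of every maximal chain of full groups from $Q$ to $Q'$. It is also the length of $T^G(Q',Q)$ for any full $G\ge Q'$. Put
$$d(F_\alpha,F_\beta)=\ell(P(\alpha,\beta),F_\alpha).$$
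This function is symmetric by Lemma 5.1, and it vanishes only when $F_\alpha=F_\beta$. Call $M(\alpha,\beta)$ *prime* if $d(F_\alpha,F_\beta)=1$. Let $\mathcal X$ be the graph whose vertices are the levels, with an edge between any two levels at distance one.

Recall that a connected graph is *median* if any three vertices have exactly one *median*, that is, a vertex lying on a geodesic between each two of them. Median graphs are the 1-skeleta of CAT(0) cube complexes [Ch].

**Theorem 7.1.** *The graph $\mathcal X$ is median. Hence $\mathrm{Aut}_0F^{\rm acy}$ acts on a CAT(0) cube complex, transitively on the vertices, with vertex stabilizer $\mathcal M_{g,1}$.*

*Proof.* Suppose that $M(\alpha,\beta)=M(\alpha,\delta)\cdot M(\delta,\beta)$, and put $P=P(\alpha,\beta)$. By (3.1),
$$T(P,F_\delta)=T^P(P(\alpha,\delta),F_\delta)\oplus T^P(P(\delta,\beta),F_\delta).$$
So $\ell(P,P(\alpha,\delta))=d(F_\delta,F_\beta)$, and $d$ is additive under such a decomposition. By Lemma 6.1 and induction, any two levels are then joined by an edge path of length $d$.

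With $\delta$ as in Proposition 6.2, additivity gives
$$d(F_\alpha,F_\beta)+d(F_\beta,F_\gamma)=d(F_\alpha,F_\gamma)+2\,d(F_\beta,F_\delta).\tag{7.1}$$
Thus $d$ is the path metric of $\mathcal X$, and $F_\delta$ is a median of the three levels. Equation (7.1) also shows that $F_\beta$ lies on a geodesic from $F_\alpha$ to $F_\gamma$ only if $F_\beta=F_\delta$. In that case $M(\alpha,\gamma)=M(\alpha,\beta)\cdot M(\beta,\gamma)$.

Let $F_\eta$ be any median of $F_\alpha,F_\beta,F_\gamma$. By the preceding observation,
$$P(\beta,\eta)\le P(\beta,\alpha)\cap P(\beta,\gamma)=P(\beta,\delta).$$
All medians have the same distance from $F_\beta$, so these two groups are equal. Lemma 6.1 then gives $F_\eta=F_\delta$.

The group $\mathrm{Aut}_0F^{\rm acy}$ permutes the full subgroups of $F^{\rm acy}$, so it preserves $d$. It is transitive on levels by definition, and the stabilizer of $F$ is $\mathcal M_{g,1}$ by Theorem 1.1. ∎

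**Corollary 7.2.** *The group $\mathrm{Aut}_0F^{\rm acy}$ has the following presentation. The generators are the mapping cylinders and the prime faithful cylinders. The relations are:*

1. *$M_1M_2=M_3$, whenever this holds for the cylinders and $M_1$ or $M_2$ is a mapping cylinder;*
2. *$M\overline M=1$;*
3. *$M_1M_2=M_3M_4$, whenever the $M_i$ are prime and the two products are the same faithful cylinder.*

*Proof.* The relations hold in $\mathrm{Aut}_0F^{\rm acy}$. The partial products of a word trace an edge path in $\mathcal X$ starting at $F$, and connectedness shows that the generators generate. Two words with the same path and the same value differ by relations (1).

The cube complex is simply connected. So a closed path can be contracted by inserting and deleting backtracks, and by replacing two consecutive sides of a square with the other two. Modulo (1), the first move is relation (2).

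In the second move both paths are geodesics. The corresponding products are therefore faithful. After adjusting by a mapping class they induce the same automorphism, so they are isomorphic by Lemma 5.1. This is relation (3). ∎

**Corollary 7.3.** *Every finite subgroup of $\mathrm{Aut}_0F^{\rm acy}$ is a 2-group. Hence every element of odd order in $\mathcal H_{g,1}$ acts trivially on $F^{\rm acy}$.*

*Proof.* A finite subgroup fixes a point of the CAT(0) cube complex, and so preserves a cube. Since $\mathcal M_{g,1}$ is torsion-free, the subgroup permutes the vertices of this cube freely. Their number is a power of two. ∎
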